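# The topological types of properly embedded constant mean curvature surfaces in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which surfaces, of finite or infinite topological type, can be properly embedded in $\mathbb R^3$ with nonzero constant mean curvature. Apart from orientability, the only obstructions are those found by Alexandrov, Meeks, and Korevaar–Kusner–Solomon. In particular, there are embedded examples with three ends and any genus. The proof rests on a gluing theorem for finite or infinite balanced graphs that is uniform in the graph and in the ratios of the neck sizes.

## 1. Introduction

Surfaces are connected and have no boundary. *CMC* means that the average $H$ of the principal curvatures is $1$.

**Known results.** A properly embedded surface in $\mathbb R^3$ is orientable. If it is CMC, three further restrictions apply.

- If it is compact, it is a sphere (Alexandrov [A]).
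- If it has finite genus, it cannot have exactly one end (Meeks [Me]).
- If it has finite genus and two ends, it is a Delaunay unduloid (Korevaar–Kusner–Solomon [KKS]).

Kapouleas [Ka] constructed CMC surfaces of every finite genus with any finite number $k\ge3$ of ends. In general these are only Alexandrov embedded and may intersect themselves; see the introduction of [BK]. Breiner and Kapouleas [BK] obtained many embedded examples (see also Traizet [T]). Their three-ended examples have genus $0$ or $1$. The strongest previous result is due to Kleene [Kl], who gives embedded examples of every finite genus with any finite number $k\ge4$ of ends. This left open the case of three ends and higher genus.

In infinite topology there are many examples, beginning with Lawson's periodic surfaces [L], but to my knowledge no general realization theorem. Such a theorem is known in hyperbolic space for $0\le H<1$ [C].

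**New results.** We settle the realization problem for all topological types.

**Theorem 1.** *A surface admits a proper CMC embedding in $\mathbb R^3$ if and only if it is orientable and is none of the following:*

1. *a compact surface of positive genus;*
2. *a surface of finite genus with exactly one end;*
3. *a surface of finite positive genus with exactly two ends.*

*When an embedding exists, it can be chosen with bounded second fundamental form.*

**Theorem 2.** *For every sufficiently small $\tau>0$ the following holds. For every $g\ge0$ there is a properly embedded CMC surface of genus $g$ with three ends. The ends are asymptotic to unduloids of parameter $\tau$ whose directions make mutual angles $2\pi/3$.*

The parameter $\tau$, defined in §4, is approximately the neck radius. Complete embedded CMC surfaces of finite topology are proper [MT]. Hence a complete embedded CMC surface of finite genus $g$ with $k<\infty$ ends exists exactly when $k\ge3$ or $(g,k)\in\{(0,0),(0,2)\}$.

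**Method.** As in [Ka], we replace the vertices of a balanced graph by spheres and its edges by unduloids. For Theorem 2 the graph is a letter A with apex angle $\pi/3$ and $g$ crossbars. Each crossbar bends the legs outward. Every crossbar after the first therefore meets them at less than $\pi/3$, the angle at which two chains of unit spheres begin to overlap.

Breiner and Kapouleas observed that the period of an unduloid exceeds $2$ by much more than $\tau$, and used this to allow the angle $\pi/3$ itself. We use it to go slightly below $\pi/3$. This requires crossbars far thinner than the legs, and hence estimates that are independent of the ratios of the neck sizes. The flexibility hypothesis of [Ka, BK] is replaced by a convex minimization, which also works on infinite graphs.

The treatment of Fourier modes on the ends follows Mazzeo–Pacard [MP]. Long Delaunay edges were used by Ratzkin [Ra] and Jleli–Pacard [JP]. Solving a separate equation on each summand is a device familiar from gauge theory [DK]. The existence proof does not use any earlier gluing theorem.

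## 2. The gluing theorem

A *network* $\Gamma$ is a connected, finite or countable graph with vertices placed at points $x_v\in\mathbb R^3$. Each edge is either a segment between two vertices, of length $\ell_e>0$, or a ray issuing from a vertex. There are three edges at each vertex, and no two segments join the same pair of vertices. Two edges are *adjacent* if they share a vertex.

We write $e\in v$ when $e$ is oriented away from its vertex $v$. Its unit direction is $\omega_e$, and $\bar e$ denotes a reversed segment. Each edge has a weight $\tau_e>0$, and we require *balancing*:
$$\sum_{e\in v}F_e=0,\qquad F_e=\tau_e\omega_e .$$
Put $\tau_v=\max_{e\in v}\tau_e$.

A *perturbation* of $\Gamma$ is a choice of new positions $\hat x_v$ such that
$$|(\hat x_w-\hat x_v)-(x_w-x_v)|\le \ell_e^{3/4}\quad\text{for every segment }e=vw .$$
Segments follow their endpoints, and rays keep their directions. A perturbation need not be balanced.

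Given $\tau_0>0$, call $\Gamma$ *admissible* if the following hold.

- **(N1)** All weights are at most $\tau_0$, and the angles between the edges at each vertex $v$ are at least $\pi/3-\tau_v$.
- **(N2)** The segments satisfy $\ell_e\ge\tau_e^{-8}$ and $\sum 1/\ell_e\le1$.
- **(N3)** In every perturbation of $\Gamma$, any two nonadjacent edges are at distance greater than $4$.

Let $\Sigma(\Gamma)$ be the orientable surface made of a pair of pants for each vertex, an annulus for each segment, and a half-open annulus for each ray. Its genus is the first Betti number of $\Gamma$, and its ends are those of $\Gamma$. An end is nonplanar exactly when each of its neighbourhoods in $\Gamma$ contains a cycle.

**Theorem 3.** *There is a universal $\tau_0>0$ such that $\Sigma(\Gamma)$ has a proper CMC embedding for every admissible network $\Gamma$. Each ray $e$ gives an end asymptotic to an unduloid with parameter $\tau_e$ and direction $\omega_e$. If $\inf\tau_e>0$, the second fundamental form is bounded.*

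We deduce Theorems 1 and 2 in §3 and prove Theorem 3 in §§4–8.

## 3. Networks of every topological type

Fix $0<\tau\le\tau_0/2$. Call a network *good* if it is finite and admissible, $\sum1/\ell_e<1$, and its rays have distinct directions.

### 3.1. Blocks and the proof of Theorem 2

A *block* is a finite planar network satisfying (N1), whose edges meet only at common vertices, and which has exactly three rays, in distinct directions.

For $\tau\le t\le\sqrt3\,\tau$, let $\mathsf Y_t$ have one vertex and three rays of weights $t,\tau,\tau$. Its smallest angle is $2\arccos(t/2\tau)\ge\pi/3$, so it is a block. Put $\mathsf A_0=\mathsf Y_\tau$.

For $g\ge1$ set $m=\tau/2$, and choose
$$m/\sqrt3=h_0<h_1<\dots<h_{g-1}\le h_0+m^2,\qquad h_g=\sqrt3\,m .$$
The network $\mathsf A_g\subset\mathbb R^2$ has vertices $p_0^+=p_0^-=0$ and $p_j^\pm=\sum_{i<j}(\pm h_i,m)$ for $1\le j\le g$. Its edges are:

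- a ray from $0$ with $F=(0,-2m)$;
- segments from $p_j^\pm$ to $p_{j+1}^\pm$ with $F=(\pm h_j,m)$, for $0\le j<g$;
- rays from $p_g^\pm$ with $F=(\pm h_g,m)$;
- crossbars $p_j^-p_j^+$ of weight $h_j-h_{j-1}$, for $1\le j\le g$.

It is balanced, and all its weights are at most $\tau$. The angles at $0$ are $\pi/3,5\pi/6,5\pi/6$. With $\theta_j=\arctan(h_j/m)$, the angles at $p_j^\pm$ for $j\ge1$ are
$$\pi/2-\theta_{j-1},\qquad \pi/2+\theta_j,\qquad \pi-(\theta_j-\theta_{j-1}).$$
Since $\theta_{j-1}\le\pi/6+m$ and $\tau_v\ge m$, condition (N1) holds. Thus $\mathsf A_g$ is a block with Betti number $g$. Its rays have weight $\tau$ and make mutual angles $2\pi/3$.

Dilate $\mathsf A_g$ by a large factor $R$, keeping the weights. Segment lengths and distances between nonadjacent edges are then of order $R$. Up to a translation, a perturbation moves every edge by $O(R^{3/4})$. So $R\,\mathsf A_g$ is good for large $R$, and Theorem 3 gives Theorem 2. ∎

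### 3.2. Enlarging a good network

**Lemma 4.** *Let $\Gamma$ be good. For large $R$, let $\Gamma_R$ be a finite network obtained by cutting off some rays of $\Gamma$ at distinct new vertices and adding further vertices and edges. Assume that the $\Gamma_R$ have the same abstract graph, satisfy (N1), and have weights bounded below by a positive constant.*

*Assume also that the vertices and ray directions of $R^{-1}\Gamma_R$ converge as $R\to\infty$, and that in the limit figure:*

- *the new vertices are distinct, and the added edges miss $0$;*
- *nonadjacent edges are disjoint outside $0$;*
- *the rays have distinct directions.*

*Then $\Gamma_R$ is good for large $R$.*

*Proof.* The added segments and the cut rays have lengths of order $R$, so only (N3) needs proof. Suppose it fails along a sequence $R\to\infty$. Then there are perturbations with points $p,p'$ on two fixed nonadjacent edges such that $|p-p'|\le4$. Translate so that one old vertex stays fixed. Old vertices move by $O(1)$ and new ones by $O(R^{3/4})$. Along a subsequence, one of four cases occurs.

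1. $p$ is bounded. Then both edges come from $\Gamma$. In the limit the cut rays become rays with their original directions, and we get a perturbation of $\Gamma$ violating (N3).
2. $|p|\to\infty$ and $|p|/R\to0$. Then both edges come from rays of $\Gamma$, and both have direction $\lim p/|p|$.
3. $p/R$ has a nonzero limit. This point lies on both edges of the limit figure.
4. $|p|/R\to\infty$. Then two rays of the limit figure have the same direction.

Each case contradicts the hypotheses. ∎

The lemma gives three operations on good networks.

**Attaching a block.** Let $e\in v$ be a ray with direction $\omega$, and let $\mathsf B$ be a block with a ray of the same weight. Place $\mathsf B$ so that this ray is $\{t\omega:t\le1\}$. Rotate $\mathsf B$ about it so that the plane of $\mathsf B$ contains no ray direction of $\Gamma$ other than $\pm\omega$. This excludes only finitely many rotations.

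Cut $e$ at $x_v+R\omega$ and attach there the rest of $x_v+R\,\mathsf B$. Lemma 4 applies. Indeed, a ray of $\Gamma$ with direction $-\omega$ becomes, in the limit, a subset of the discarded ray of $\mathsf B$. The other uncut rays meet the plane of $\mathsf B$ only at $0$.

**Bridging.** Let $e\in v$ and $e'\in v'$ be rays of weight $\tau$. Suppose their directions $\omega,\omega'$ make an angle $\phi\in(0,\pi)$ and span a plane containing no other ray direction. Choose a convex quadrilateral $0,y_1,y_2,y_3$ with $y_1\in\mathbb R_+\omega$ and $y_3\in\mathbb R_+\omega'$, whose angle at each $y_i$ is
$$\vartheta=(2\pi-\phi)/3\in(\pi/3,2\pi/3).$$
Cut $e$ at $x_v+Ry_1$ and $e'$ at $x_{v'}+Ry_3$. Connect both points to $Ry_2$ by segments of weight $\tau$. At each of the three new vertices, add the ray that restores balancing.

The weights of these rays tend to $2\tau\cos(\vartheta/2)\in(\tau,\sqrt3\,\tau)$. The rescaled rays tend to the outward bisectors at the $y_i$. These point into the interiors of distinct normal cones of the quadrilateral, so Lemma 4 applies. Finally, attach a block $\mathsf Y_t$ to each of the three rays, so that all new rays have weight $\tau$.

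**Joining.** Let $e,e'$ be any two rays of weight $\tau$. Attach $\mathsf A_0$ to $e$, rotated so that one new direction $\omega_1$ is parallel to no other ray direction. Then attach $\mathsf A_0$ to $e'$, with new directions $\omega_2$ and $\omega_{e'}-\omega_2$.

As this second block rotates, $\omega_2$ describes a small circle, which meets each plane through $0$ at most twice. We may therefore choose $\omega_2$ outside all planes spanned by $\omega_1$ and another existing ray direction, including $\omega_{e'}$. The plane of $\omega_1,\omega_2$ then contains no other ray direction, and we bridge these two rays.

The vertices created by joining span a connected graph, and all the new rays have weight $\tau$.

### 3.3. Proof of Theorem 1

Necessity follows from [A, Me, KKS]. The sphere and the cylinder are CMC. Let $\mathcal S$ be any other surface allowed by the theorem.

Its space of ends $E$ can be regarded as a nonempty closed subset of $\{0,1\}^{\mathbb N}$. The nonplanar ends form a closed subset $E'$, which is empty exactly when the genus is finite. By the Kerékjártó–Richards theorem [Ri], a noncompact orientable surface is determined by its genus and the homeomorphism type of the pair $(E,E')$. Our hypothesis says that $|E|\ge3$ or $E'\neq\emptyset$.

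Start with a good dilate of $\mathsf A_g$, where $g$ is the genus if this is finite, and $g=0$ otherwise. We label rays by nonempty clopen subsets of $E$. If $|E|\ge3$, label the three rays by the sets of a partition of $E$. If $|E|\le2$, label them by singletons, using every point of $E$ and repeating only a point of $E'$.

Now proceed in rounds. In each round, treat every label $Z$ present at its start as follows.

- **$Z$ has more than one point.** Then it labels exactly one ray. Attach $\mathsf A_1$ to this ray if $Z\cap E'\ne\emptyset$, and $\mathsf A_0$ otherwise. Split $Z$ according to the first coordinate that is not constant on it, and label the two new rays by the two parts.
- **$Z$ is a point of $E\setminus E'$.** Leave its single ray alone.
- **$Z$ is a point of $E'$.** Attach $\mathsf A_0$ to one of its rays, so that it has rays $e_1,\dots,e_n$ with $n\ge2$. Join $e_1$ to $e_2$, then join one of the resulting rays to $e_3$, and so on. All new rays get the label $Z$.

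Each round produces a good network. Let $\Gamma_\infty$ be the limit. Every ray either stays forever or becomes a segment, and segments never change. So (N1) and (N2) hold in $\Gamma_\infty$. Any two of its edges are edges of some finite stage, and a perturbation of $\Gamma_\infty$ restricts to a perturbation of that stage. Hence (N3) holds too. Every weight occurs in $\mathsf A_g$ or $\mathsf A_1$, or is at least $\tau$, so $\inf\tau_e>0$.

It remains to identify the topology. The labels after round $n$ form a clopen partition $\mathcal P_n$ of $E$. These partitions are nested, and their mesh tends to $0$. Delete from $\Gamma_\infty$ the vertices and segments present after round $n$. The remaining components correspond bijectively to the members of $\mathcal P_n$, because rays with the same label are connected in the next round and rays with different labels never are. Thus the end space of $\Gamma_\infty$ is $\varprojlim\mathcal P_n=E$.

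If $Z\cap E'=\emptyset$, the component of $Z$ is a tree. Otherwise it contains a cycle, coming either from a block $\mathsf A_1$ or from two successive rounds of joining. Since $E'$ is closed, the nonplanar ends are exactly the points of $E'$. If $E'=\emptyset$, the Betti number is $g$.

Therefore $\Sigma(\Gamma_\infty)\cong\mathcal S$, and Theorem 3 completes the proof. ∎

## 4. Unduloids

From now on $C$ and $c$ are positive universal constants, and $\tau_0$ is decreased finitely many times. Fix $\alpha\in(0,1)$. For a function on a cylinder, $|u|_k(s)$ denotes its $C^{k,\alpha}$ norm on $[s-1,s+1]\times S^1$.

For $0\le\tau\le1/8$, let $r_\pm=(1\pm\sqrt{1-4\tau})/2$ and solve
$$r''=(1-2\tau)r-2r^3,\qquad z'=r^2+\tau,\qquad r(0)=r_+,\quad r'(0)=z(0)=0 .$$
Then $r'^2+z'^2=r^2$. For a unit vector $\omega$, and $\theta$ in the unit circle of $\omega^\perp$, put
$$D_{\tau,\omega}(s,\theta)=r(s)\theta+z(s)\omega .$$
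This is a conformal CMC immersion with outward normal $\nu=(z'\theta-r'\omega)/r$. It depends smoothly on $\tau$, including at $\tau=0$. There $r=\operatorname{sech}s$ and $z=\tanh s$, which gives the twice punctured unit sphere.

For $\tau>0$ it is the *unduloid of parameter $\tau$*. The function $r$ is even and oscillates between $r_+$ and $r_-\in[\tau,2\tau]$ with some period $T$. The function $z$ is odd, and $z(s+T)=z(s)+P$. The substitution $r-\tau/r=\sqrt{1-4\tau}\,\sin t$ gives $dz=r\,dt$ and $r+\tau/r=(\sin^2t+4\tau\cos^2t)^{1/2}$. Hence
$$P(\tau)=\int_{-\pi/2}^{\pi/2}(\sin^2t+4\tau\cos^2t)^{1/2}dt,\qquad T(\tau)=2\int_{-\pi/2}^{\pi/2}(\sin^2t+4\tau\cos^2t)^{-1/2}dt .$$
It follows that $2\pi\le T=2\log(1/\tau)+O(1)$, and that
$$2\le P\le\pi,\qquad 2\le P'\le\frac{P}{2\tau},\qquad \lim_{\tau\to0}\frac{P(\tau)-2}{\tau}=\infty. \tag{1}$$
The same substitution shows that, as $\tau\to0$, the unduloid converges locally in Hausdorff distance to the chain of unit spheres centred at $2\mathbb Z\omega$. Since $|r'|\le r$, we also have
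$$r(s)\ge\tfrac12\mathrm e^{-|s|},\qquad r(s)\le r_-\mathrm e^{|T/2-s|}. \tag{2}$$

**Normal graphs.** The principal curvatures are $1\pm\tau/r^2$. Put $V_\tau=2(r^2+\tau^2/r^2)$. Since $r+\tau/r\le1$, we have $0\le V_\tau\le2$ and $|V_\tau'|\le4$. Wherever $|U|_2\le cr$,
$$2r^2\big(1-H(D+U\nu)\big)=(\partial_s^2+\partial_\theta^2+V_\tau)U+Q(U),\qquad |Q(U)|_0\le C|U|_2^2/r. \tag{3}$$
The linear term is $r^2$ times the Jacobi operator. To bound $Q$, dilate the band $|s-s_0|\le1$ by $1/r(s_0)$. By the differential equations above, the dilated bands are uniformly nondegenerate and have uniformly bounded derivatives. Taylor's formula applied to the graph of $U/r(s_0)$ gives the bound.

By (2), $V_\tau\le C\mathrm e^{-2s}$ when $s\ge0$ and $\mathrm e^{-2s}\ge\tau$. Using $V_\tau\le2$ for larger $s$, we obtain
$$V_\tau\,\mathrm e^{-2s}\le C\mathrm e^{-4s}+2\tau^{1/3}\mathrm e^{-4s/3}\qquad(s\ge0). \tag{4}$$

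**Flux** [KKS]. Let $X$ be an immersion with unit normal $\nu$. Let $\gamma$ be a closed curve with a chosen conormal, oriented so that $dX\times\nu$ points along that conormal. Its flux is
$$\Phi(\gamma)=\frac1{2\pi}\int_\gamma(X-\nu)\times dX .$$
It is invariant under translations. For a compact domain $\Omega$ with outward conormal, Stokes' theorem gives
$$\Phi(\partial\Omega)=\frac1\pi\int_\Omega(1-H)\,\nu\,dA. \tag{5}$$
A circle $s=\text{const}$ on $D_{\tau,\omega}$, with conormal towards increasing $s$, has flux $(z'-r^2)\omega=\tau\omega$.

The next lemma is what allows angles below $\pi/3$.

**Lemma 5.** *For every $\Lambda>0$ there is $\tau_\Lambda>0$ with the following property. If $0<\tau'\le\tau\le\tau_\Lambda$ and $\angle(\omega,\omega')\ge\pi/3-\Lambda\tau$, then the parts $\{s\ge3\}$ of $D_{\tau,\omega}$ and $D_{\tau',\omega'}$ are at distance greater than $\Lambda\tau$.*

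*Proof.* Otherwise there is a sequence with $\tau\to0$ and points $p,p'$ on the two surfaces with $|p-p'|=O(\tau)$. These points lie within distance $1$ of the two half-axes, so they are bounded. Pass to a subsequence along which the points and directions converge. The limit directions $\omega_\infty,\omega'_\infty$ make an angle of at least $\pi/3$.

The first surface converges to the union of the cap $\{s\ge3\}$ of the unit sphere and the unit spheres centred at $2k\omega_\infty$, $k\ge1$. This set lies in the solid cone of half-angle $\pi/6$ about $\omega_\infty$. It touches the boundary of the cone only on the sphere $k=1$, at distance $\sqrt3$ from $0$. The same holds for the second surface. Hence the limit angle is $\pi/3$, and $p,p'\to\omega_\infty+\omega'_\infty$.

This limit point is off both axes. Write $P_1=P(\tau)$ and $P_2=P(\tau')$. Periodicity and smooth dependence on the parameter give
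$$|p-P_1\omega|=1+O(\tau),\qquad |p'-P_2\omega'|=1+O(\tau).$$
Therefore
$$4+O(\tau)\ge|P_1\omega-P_2\omega'|^2\ge P_1^2+P_2^2-P_1P_2-O(\tau)\ge P_1P_2-O(\tau)\ge2P(\tau)-O(\tau).$$
This contradicts the limit in (1). ∎

## 5. Linear theory

Put $\mu=4/3$ and
$$B_\tau=\mathrm e^{-2s}+\tau^{1/3}\mathrm e^{-\mu s},\qquad W_\tau=\mathrm e^{-3s}+\tau^{1/3}\mathrm e^{-\mu s}.$$
For $s\ge0$ we have
$$\mathrm e^{s}B_\tau^2\le2W_\tau,\qquad B_\tau\le C(\mathrm e^{-2s}+\tau)\le Cz', \tag{6}$$
using Young's inequality and (2). The first estimate will control the nonlinear terms. The second will keep arbitrarily thin necks embedded.

### 5.1. One end

**Lemma 6.** *There is a universal $s_1\ge7$ with the following property. Let $V(s)$ satisfy $0\le V\le2$ and $|V'|\le4$. Let $u$ be a function on $[3,\infty)\times S^1$ with $|u|_2=O(\mathrm e^{-\mu s})$. Put $f=(\partial_s^2+\partial_\theta^2+V)u$ and $m=\sup_{s\le s_1}|u|$.*

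*(a) If $|f|_0\le\kappa\,\mathrm e^{-\mu s}$ for $s\ge4$, then $|u|_2\le C(\kappa+m)\mathrm e^{-\mu s}$ for $s\ge5$.*

*(b) If $V=V_\tau$ and $|f|_0\le\kappa W_\tau$ for $s\ge4$, then $|u|_2\le C(\kappa+m)B_\tau$ for $s\ge5$.*

*Proof.* Let $W=\mathrm e^{-\mu s}$ in case (a) and $W=W_\tau$ in case (b).

For the Fourier modes $j=0,\pm1$, put $E_j=(|u_j|^2+|u_j'|^2)^{1/2}$. Since $|1+j^2-V|\le2$, we have $|E_j'|\le E_j+|f_j|$ almost everywhere. As $\mathrm e^sE_j\to0$,
$$E_j(s)\le\int_s^\infty \mathrm e^{t-s}|f_j(t)|\,dt\le C\kappa W(s).$$

Let $h(s)$ be the $L^2(S^1)$ norm of the sum of the modes $|j|\ge2$. Wherever $h>0$,
$$h''+(V-4)h\ge-C\kappa W .$$
Take $\varphi=\frac92\mathrm e^{-\mu s}$ in case (a), and $\varphi=\mathrm e^{-2s}-\mathrm e^{-3s}+14\tau^{1/3}\mathrm e^{-\mu s}$ in case (b). We claim that
$$\varphi''+(V-4)\varphi\le-W\quad\text{for }s\ge s_1 .$$
In case (a) this follows from $\mu^2+V-4\le-2/9$. In case (b) the left side is at most
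$$V\mathrm e^{-2s}-5\mathrm e^{-3s}-3\tau^{1/3}\mathrm e^{-\mu s},$$
so the claim follows from (4) if $s_1$ is large.

Since $V-4<0$ and $h\to0$, the maximum principle gives $h\le C(\kappa+m)\varphi$ for $s\ge s_1$. Interior elliptic estimates turn these $L^2$ bounds into the stated ones. ∎

### 5.2. One vertex

Fix a vertex $v$ of a network satisfying (N1). Let $M_v=S^2\setminus\{\omega_e:e\in v\}$, with position vector $q$. For $e\in v$ define coordinates $(s_e,\theta)$ by $q=D_{0,\omega_e}(s_e,\theta)$. The three caps $\{s_e\ge2\}$ have radius less than $\pi/8$, so they are disjoint. Write $M_v^t=\{s_e\le t\text{ for all }e\in v\}$.

Fix a smooth $\beta:\mathbb R\to[0,1]$ that vanishes for $s\le2$ and satisfies $\beta(s)+\beta(5-s)=1$. Put
$$\beta_e=\beta(s_e),\qquad\zeta=1-\sum\beta_e,\qquad\rho=\zeta+\sum\beta_e\operatorname{sech}s_e,\qquad\mathcal L^0=\rho^2(\Delta_{S^2}+2).$$
Given numbers $\hat\tau_e\in[\tau_e/2,2\tau_e]$, define
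$$\mathcal L=\mathcal L^0+\sum\beta_e\big(V_{\hat\tau_e}(s_e)-2\rho^2\big).$$
On $\{s_e\ge3\}$ this is $\partial_s^2+\partial_\theta^2+V_{\hat\tau_e}$.

For $\lambda\in\mathbb R^3$, and $a=(a_e)_{e\in v}\in(\mathbb R^3)^3$ with $\sum a_e=0$, set
$$\mathcal A_v(u,a,\lambda)=\mathcal Lu+\mathcal L^0\Big(\sum\beta_e\,a_e\cdot q\Big)+\zeta\,\lambda\cdot q .$$
The last two terms are supported in $M_v^3$. The vectors $a_e$ will translate the three ends. We use the norm
$$\|u\|_{k,\mu}=\|u\|_{C^{k,\alpha}(M_v^5)}+\max_{e\in v}\,\sup_{s_e\ge4}\frac{|u|_k(s_e)}{\mathrm e^{-\mu s_e}} .$$
The norms $\|\cdot\|_{k,B}$ and $\|\cdot\|_{k,W}$ are defined in the same way, with denominators $B_{\tau_e}$ and $W_{\tau_e}$.

**Lemma 7.** *Let $\tau_0$ be small and $\|f\|_{0,\mu}<\infty$. Then $\mathcal A_v(u,a,\lambda)=f$ has a unique solution with $\|u\|_{2,\mu}<\infty$. Moreover,*
$$\|u\|_{2,B}+|a|+|\lambda|\le C\|f\|_{0,W}.$$

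*Proof.* For $t\in[0,1]$, let $\mathcal A^t$ be $\mathcal A_v$ with $\mathcal L$ replaced by $(1-t)\mathcal L^0+t\mathcal L$.

*Injectivity of $\mathcal A^0$.* Suppose $\mathcal A^0(u,a,\lambda)=0$. The function $\tilde u=u+\sum\beta_e\,a_e\cdot q$ is bounded. It therefore extends across the punctures as a solution of
$$(\Delta_{S^2}+2)\tilde u=-\rho^{-2}\zeta\,\lambda\cdot q .$$
Pairing with $\lambda\cdot q$ gives $\lambda=0$. So $\tilde u=d\cdot q$ for some $d\in\mathbb R^3$. On the end $e$ we get $(d-a_e)\cdot q=O(\mathrm e^{-\mu s})$, and $\mu>1$ forces $a_e=d$. Since $\sum a_e=0$, we conclude that $d$, $a$ and $u$ vanish.

*A uniform estimate.* We claim that, for small $\tau_0$,
$$\|u\|_{2,\mu}+|a|+|\lambda|\le C\|\mathcal A^t(u,a,\lambda)\|_{0,\mu}. \tag{7}$$
By Lemma 6(a) and interior estimates, the left side is at most
$$C\Big(\|\mathcal A^t(u,a,\lambda)\|_{0,\mu}+\sup_{M_v^{s_1}}|u|+|a|+|\lambda|\Big).$$
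If the claim failed, there would be a sequence with $\tau_v\to0$, left side equal to $1$, and $\|\mathcal A^t(u,a,\lambda)\|_{0,\mu}\to0$. Along a subsequence the three directions converge, and $(u,a,\lambda)$ converges locally. By the last bound the limit is nonzero. It satisfies $u=O(\mathrm e^{-\mu s})$ and lies in the kernel of $\mathcal A^0$ for the limit directions, a contradiction.

*Surjectivity.* First let $t=0$ and let $f$ have compact support. Choose $\lambda$ so that $\rho^{-2}(f-\zeta\lambda\cdot q)$ is orthogonal to the linear functions, and solve
$$(\Delta_{S^2}+2)\tilde u=\rho^{-2}(f-\zeta\lambda\cdot q)\quad\text{on }S^2 .$$
Choose $a_e$ so that $a_e\cdot q$ has the same value and gradient as $\tilde u$ at $\omega_e$. Adding a linear function to $\tilde u$ arranges $\sum a_e=0$. Then $u=\tilde u-\sum\beta_e\,a_e\cdot q$ satisfies $|u|_2=O(\mathrm e^{-2s})$ and solves the equation.

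A general $f$ is handled by truncating it and passing to a local limit, using (7). The method of continuity now shows that $\mathcal A^1=\mathcal A_v$ is bijective. The asserted estimate follows from (7) and Lemma 6(b), since the weights for $\tau_e$ and $\hat\tau_e$ are comparable. ∎

## 6. Closing the cycles

Fix an admissible network. A segment $e$ will be replaced by
$$N_e=\lceil\ell_e/P(\tau_e)\rceil\in[\ell_e/\pi,\ell_e]$$
periods of an unduloid. One period of an unduloid with flux $F$ advances by the vector
$$p(F)=P(|F|)\,F/|F| .$$
We must adjust the fluxes so that every cycle closes up while balancing is preserved.

An *edge field* $y$ assigns a vector $y_e\in\mathbb R^3$ to each oriented edge, with $y_{\bar e}=-y_e$ on segments and $y_e=0$ on rays.

**Lemma 8.** *Let $\eta,b$ be edge fields with $|\eta_e|\le\mathrm e^{-\ell_e/2}$ and $|b_e|\le4$. There is an edge field $\xi=\xi(\eta,b)$, depending continuously on $(\eta,b)$ in the product topology, such that:*

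1. *$|\xi_e|\le C\ell_e^{-1/2}\le\tau_e^2$ on every segment;*
2. *$\sum_{e\in v}(\xi_e+\eta_e)=0$ at every vertex;*
3. *the vectors $N_e\big(p(F_e+\xi_e)-p(F_e)\big)+b_e$ sum to zero around every cycle.*

*Proof.* Extend $P$ beyond $1/8$ by its tangent line, and put $\Psi(F)=\int_0^{|F|}P(t)\,dt$. Then $\nabla\Psi=p$ away from $0$. By (1), $P(t)-2t$ is positive and nondecreasing, so $\Psi(F)-|F|^2$ is convex. Set
$$G_e(x)=\Psi(F_e+x)-\Psi(F_e)-p(F_e)\cdot x .$$
Then $G_e(x)-|x|^2$ is convex and nonnegative. The $G_e$ are uniformly Lipschitz on bounded sets, and $G_e(0)=0$.

In the sums below each segment is counted once. Let $\mathcal Z$ be the Hilbert space of edge fields with
$$\sum_{e\in v}y_e=0\ \text{ for all }v,\qquad\|y\|^2=\sum N_e|y_e|^2<\infty .$$
Define $J:\mathcal Z\to(-\infty,\infty]$ by
$$J(y)=\sum N_eG_e(y_e-\eta_e)+\sum b_e\cdot y_e .$$
By (N2), both $\sum1/N_e$ and $\sum N_e\mathrm e^{-\ell_e/2}$ are at most $C$. Hence
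$$\|\eta\|\le C,\qquad J(0)\le C,\qquad J(y)\ge\|y-\eta\|^2-C\|y\| .$$
Also $J$ is lower semicontinuous, and $J-\|\cdot\|^2$ is convex. So $J$ has a unique minimizer $y$. It satisfies $\|y\|\le C$ and
$$J(y')\ge J(y)+\|y'-y\|^2\quad\text{for all }y'\in\mathcal Z. \tag{8}$$

Put $\xi=y-\eta$. Then (ii), the second assertion, holds by construction. The first follows from $\|\xi\|\le C$ and $\ell_e\ge\tau_e^{-8}$. In particular $F_e+\xi_e\ne0$. We may therefore differentiate $J$ in the direction of a constant vector carried around a cycle, which gives the third assertion.

For other data $(\eta',b')$, the corresponding functional satisfies $J-\delta\le J'\le J+\delta$ on the ball $\|y\|\le C$, where
$$\delta=C\sum N_e|\eta_e-\eta_e'|+C\Big(\sum|b_e-b_e'|^2/N_e\Big)^{1/2}.$$
By (8), the two minimizers differ by at most $\sqrt{2\delta}$. By dominated convergence, $\delta\to0$ when the data converge edge by edge. ∎

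## 7. Construction of the immersion

### 7.1. The pieces

Let $\xi$ be an edge field with $|\xi_e|\le\tau_e^2$, and write $F_e+\xi_e=\hat\tau_e\hat\omega_e$ with $|\hat\omega_e|=1$. Let $R_e$ be the rotation of smallest angle taking $\omega_e$ to $\hat\omega_e$. Then $R_{\bar e}=R_e$ and $|R_e-I|\le C\tau_e$. Put $D_e=R_eD_{\hat\tau_e,\omega_e}$, and let $r_e$ be its radius function.

On $M_v$ define
$$X_v=\zeta q+\sum_{e\in v}\beta_eD_e,\qquad\hat\rho=\zeta+\sum_{e\in v}\beta_er_e,\qquad Y_v[u,a]=X_v+\sum_{e\in v}\beta_ea_e+u\nu_v ,$$
where $\nu_v$ is the outward normal of $X_v$. Define $Q_v$ by
$$2\hat\rho^2\big(1-H(Y_v[u,a])\big)=\mathcal A_v(u,a,0)+Q_v(u,a). \tag{9}$$
On the ends $\{s_e\ge3\}$, this is the term $Q(u)$ of (3).

On $M_v^5$, the left side of (9) depends smoothly on the $\hat\tau_e$, the $R_e$, $a$, and the 2-jet of $u$. When all $\hat\tau_e=0$ and $R_e=I$, it vanishes at $(u,a)=0$ and has linearization $\mathcal L^0(u+\sum\beta_e\,a_e\cdot q)$. So, for small $(u,a)$,
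$$\|Q_v(u,a)\|_{C^{0,\alpha}(M_v^5)}\le C\tau_v+C\big(\|u\|_{C^{2,\alpha}(M_v^5)}+|a|\big)^2. \tag{10}$$

Call $M_v^3$ the *core* of $v$. For a ray $e$, its *tube* is $Z_e=\{s_e\ge3\}$. For a segment $e$ from $v$ to $w$, put $L_e=N_eT(\hat\tau_e)\ge\ell_e$. Its tube is $Z_e=\{3\le s_e\le L_e-3\}$, which we identify with $Z_{\bar e}$ by $s_{\bar e}=L_e-s_e$, keeping $\theta$. The cores and tubes form $\Sigma(\Gamma)$.

Since $r$ is even and $z$ is odd,
$$D_{\bar e}(L_e-s,\theta)=D_e(s,\theta)-N_e\,p(F_e+\xi_e). \tag{11}$$
In particular the normals, and the operators $\mathcal L$ and $Q$, agree under the identification.

For a segment we use the cutoff functions
$$\chi_e=\beta\big(3+\tfrac34L_e-s_e\big),\qquad\psi_e=\beta\big(\tfrac52+\tfrac12L_e-s_e\big).$$
They drop from $1$ to $0$ near $s_e=3L_e/4$ and $s_e=L_e/2$ respectively, and $\psi_e+\psi_{\bar e}=1$.

### 7.2. A fixed point

Let $K\ge1$ be a universal constant, chosen below, and assume that $K^2\tau_0$ is small. The constants $C$ do not depend on $K$.

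Let $\mathcal K$ be the set of families $\big((u_v,a_v)_v,\xi\big)$ of the following kind. Each $u_v$ is a function on all of $M_v$, each $a_v=(a_e)_{e\in v}$ has sum zero, $\xi$ is an edge field, and
$$\|u_v\|_{2,B}+|a_v|\le K\tau_v,\qquad|\xi_e|\le\tau_e^2 .$$
Give $\mathcal K$ the product topology, using $C^2_{\rm loc}$ for each $u_v$. It is a compact convex subset of a Fréchet space. We define a map $\mathcal K\to\mathcal K$.

Given a point of $\mathcal K$, define a function $U$ on $\Sigma(\Gamma)$. On the core of $v$ and on the tubes of its rays, let $U=u_v$. On the tube of a segment $e$ from $v$ to $w$, let
$$U=\chi_eu_v+\chi_{\bar e}u_w .$$
Applying (6) from both ends of the tube gives
$$|U|_2\le CK\tau_0\,z'\le CK\tau_0\,r\quad\text{on every tube}. \tag{12}$$
So (3) applies to $U$.

*The new $(u_v,a_v)$.* Define $f_v=-Q_v(u_v,a_v)$ on the core of $v$ and on its ray ends. On the end of $M_v$ belonging to a segment $e$ from $v$ to $w$, define
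$$f_v=-\psi_eQ(U)-[\mathcal L,\chi_{\bar e}]u_w ,$$
extended by zero beyond the tube.

We estimate this last expression, writing $s=s_e$ and $L=L_e$. Only $s\le L/2+2$ matters. There (2), (3) and (6) give
$$|Q(U)|_0\le C\mathrm e^s\big(K^2\tau_v^2B_{\tau_e}^2+\mathrm e^{-2\mu(L-s)}\big)\le CK^2\tau_v^2W_{\tau_e}+C\mathrm e^{-L/6}\mathrm e^{-\mu s}.$$
The commutator is supported in $L/4-1\le s\le L/4$. Its norm there is at most
$$C\mathrm e^{-\mu(L-s)}\le C\mathrm e^{-2L/3}\mathrm e^{-\mu s}.$$
Since $L\ge\tau_e^{-8}$, we have $\mathrm e^{-L/6}\mathrm e^{-\mu s}\le\tau_eW_{\tau_e}$. On a ray end only the term $CK^2\tau_v^2W_{\tau_e}$ occurs. Together with (10), this gives
$$\|f_v\|_{0,W}\le C(\tau_v+K^2\tau_v^2).$$

Use Lemma 7 to solve $\mathcal A_v(u_v^*,a_v^*,\lambda_v)=f_v$. Then
$$\|u_v^*\|_{2,B}+|a_v^*|\le C_1(\tau_v+K^2\tau_v^2)$$
with $C_1\ge1$ universal. Choose $K=2C_1$. Once $K^2\tau_0\le1$, the right side is at most $K\tau_v$.

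*The new $\xi$.* For a segment $e$, write the flux of the circle $s_e=L_e/2$ on $D_e+U\nu$ as
$$F_e+\xi_e+\eta_e .$$
Translate the unperturbed circle so that its centre is $0$. Passing to the graph changes $X$ and $dX$ by $O(|U|_2)$, and changes $\nu$ by $O(|U|_2/r)$. The circle has length $2\pi r\le2\pi$. Hence
$$|\eta_e|\le C|U|_2(L_e/2)\le C\mathrm e^{-2L_e/3}\le\mathrm e^{-\ell_e/2}.$$
Also put
$$b_e=N_e\,p(F_e)-\ell_e\omega_e+a_e-a_{\bar e}.$$
Then $|b_e|\le\pi+2K\tau_0\le4$. Extended by zero on rays, $\eta$ and $b$ are edge fields. Let $\xi^*=\xi(\eta,b)$ be given by Lemma 8.

*Continuity.* We have defined a map $(u,a,\xi)\mapsto(u^*,a^*,\xi^*)$ from $\mathcal K$ to itself. Along a convergent sequence in $\mathcal K$, each $\eta_e$ and $b_e$ converges, so $\xi^*$ converges. For each $v$, the function $f_v$ and the coefficients of $\mathcal A_v$ converge locally uniformly. The solutions $(u_v^*,a_v^*,\lambda_v)$ are bounded in the weighted norm, and every subsequential local limit solves the limit equation. By the uniqueness in Lemma 7, they converge.

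The Schauder–Tychonoff theorem now gives a fixed point.

### 7.3. The fixed point gives a CMC immersion

*The pieces fit together.* At the fixed point consider, for each segment, the vector
$$N_e\,p(F_e+\xi_e)+a_e-a_{\bar e}=\ell_e\omega_e+N_e\big(p(F_e+\xi_e)-p(F_e)\big)+b_e .$$
These vectors sum to zero around every cycle, by Lemma 8. So there are points $\hat x_v$ such that the vector of the segment from $v$ to $w$ equals $\hat x_w-\hat x_v$. By (11), the maps $\hat x_v+Y_v[U,a_v]$ agree on the tubes. They define an immersion $Y:\Sigma(\Gamma)\to\mathbb R^3$.

By (1), $|Dp(F)|\le C/|F|$. Therefore
$$|(\hat x_w-\hat x_v)-(x_w-x_v)|\le C\ell_e^{1/2}/\tau_e+4\le C\ell_e^{5/8}\le\ell_e^{3/4}.$$
So the points $\hat x_v$ define a perturbation $\hat\Gamma$ of $\Gamma$.

*The tubes are CMC.* On the tube of a segment from $v$ to $w$ we have $\mathcal Lu_v=f_v$ and $\chi_ef_v=f_v$, and likewise for $w$. Thus
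$$\mathcal LU=f_v+f_w+[\mathcal L,\chi_e]u_v+[\mathcal L,\chi_{\bar e}]u_w=-Q(U).$$
The equation $\mathcal LU=-Q(U)$ also holds on the tube of a ray. By (3), $H=1$ on every tube.

*The cores are CMC.* On the core of $v$, equation (9) gives
$$2\hat\rho^2(1-H)=-\zeta\,\lambda_v\cdot q .$$
The flux out of this core through the tube $Z_e$ is $F_e+\xi_e+\eta_e$. For a segment this follows from (5) and the definition of $\eta_e$. For a ray it follows from (5) and the decay of $U$. By balancing and Lemma 8, the three fluxes sum to zero. So (5) gives
$$\int_{M_v^3}\hat\rho^{-2}\zeta\,(\lambda_v\cdot q)\,\nu\,dA=0 .$$
On the core, $Y-\hat x_v$ is within $CK\tau_0$ of $q$ in $C^2$. The scalar product of the integral with $\lambda_v$ is therefore at least $c|\lambda_v|^2$. Hence $\lambda_v=0$.

Thus $H\equiv1$, and the surface is smooth by elliptic regularity. The tube of a ray $e$ is an exponentially decaying graph over a translate of $D_{\tau_e,\omega_e}$. The second fundamental form is bounded by $C$ on the cores. By (12) and the dilation used for (3), it is bounded by $C/r\le C/\tau_e$ on $Z_e$.

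## 8. Embeddedness and properness

**Each tube is embedded.** Up to a translation, on $Z_e$ we have
$$Y=\Big(r+\frac{z'}rU\Big)R_e\theta+\Big(z-\frac{r'}rU\Big)\hat\omega_e .$$
By (12) the first coefficient is positive, so the image point determines $\theta$. The functions $r'/r$ and $(r'/r)'$ are uniformly bounded. By (12) again, the $s$-derivative of the second coefficient is at least $(1-CK\tau_0)z'>0$. So $Y$ is injective on $Z_e$.

**A core and its own tubes.** On $M_v^4$, the map $Y-\hat x_v$ is $C^1$-close to the inclusion of the sphere, so it is injective. For $e\in v$, consider the height $(Y-\hat x_v)\cdot\hat\omega_e$. It is at most $\tanh3+CK\tau_0$ on the core. By the monotonicity just proved, it is at least $\tanh4-CK\tau_0$ on $Z_e\cap\{s_e\ge4\}$. So these two sets have disjoint images.

**Distant pieces.** The image of each tube lies within distance $2$ of the corresponding edge of $\hat\Gamma$. The image of each core lies within distance $2$ of its vertex. By (N3), tubes of nonadjacent edges have disjoint images.

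If $v$ is not an endpoint of an edge $e$, then one of the three edges at $v$ is not adjacent to $e$. Hence $\hat x_v$ is at distance greater than $4$ from $e$ in $\hat\Gamma$. It follows that the image of a core misses all other cores, and all tubes except its own three.

**Adjacent tubes.** Suppose that $Y(Z_e)$ and $Y(Z_{e'})$ meet, where $e,e'\in v$ are distinct. We have
$$\angle(\hat\omega_e,\hat\omega_{e'})\ge\pi/3-C\tau_v .$$
The common point is within distance $2$ of the half-lines from $\hat x_v$ in both directions. It is therefore within distance $C$ of $\hat x_v$, and lies in the first $C$ periods of each tube. Every segment has at least $\tau_0^{-8}/\pi$ periods, so $U=u_v$ at both preimages.

Since $|u_v|+|a_v|\le CK\tau_v$, the parts $\{s\ge3\}$ of $D_e$ and $D_{e'}$ come within $CK\tau_v$ of each other. Balancing gives $\max(\tau_e,\tau_{e'})\ge\tau_v/2$, so $\max(\hat\tau_e,\hat\tau_{e'})\ge\tau_v/4$. This contradicts Lemma 5, applied with the universal constant $\Lambda=4CK$, once $2\tau_0\le\tau_\Lambda$.

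Hence $Y$ is injective.

**Properness.** Each edge is adjacent to at most four others. So any infinite set of edges contains infinitely many that are pairwise nonadjacent. By (N3), a bounded subset of $\mathbb R^3$ can therefore meet only finitely many edges of $\hat\Gamma$. Consequently a bounded set meets the images of only finitely many cores and tubes. Since $Y$ is proper on each of these, it is a proper embedding.

This proves Theorem 3, and with it Theorems 1 and 2. ∎
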